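\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theoremA}{Theorem A\!\!}
\newtheorem{corollaryA}{Corollary A\!\!}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\meas}{meas}
\newcommand{\e}{\mathsf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}

\begin{document}

\title{Triple products on hyperbolic manifolds\\ and totally geodesic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Y$ be a closed hyperbolic manifold of dimension $n\geq 5$. We study the integral of two fixed Laplace eigenfunctions against a third one of large eigenvalue. In mean square, its main term is a sum of products of three periods, taken over the closed totally geodesic hypersurfaces of $Y$. This gives an asymptotic formula with an explicit constant, which vanishes for all pairs of eigenfunctions exactly when $Y$ has no such hypersurface. The formula determines the number of these hypersurfaces and, when there is at least one, whether $Y$ is arithmetic. The same holds with three fixed eigenfunctions in dimension $4$ and with four in dimension $3$.
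\end{abstract}

\noindent{\footnotesize 2020 Mathematics Subject Classification : 22E45, 11F70, 22E40, 58J50}

\section*{Introduction}

Let $Y$ be a closed oriented hyperbolic manifold of dimension $n$. Let $(\phi_j)$ be a real orthonormal basis of $L^2(Y)$ with $-\Delta\phi_j=(\rho^2+t_j^2)\phi_j$, where $\rho=\frac{n-1}2$. Fix nonconstant eigenfunctions $\psi_1,\psi_2$ and put $b_j=\int_Y\psi_1\psi_2\phi_j$. For surfaces, Bernstein and Reznikov \cite{br2} write $b_j$ as an automorphic coefficient times the value of a model invariant trilinear form. With this application in view, Clerc and \O rsted \cite{co} built the model form in every dimension and showed that it is generically unique. Its value on spherical vectors is a quotient of Gamma functions (\cite{co}, \cite{ckop}), which accounts for a factor $e^{-\pi t_j/2}$ in $b_j$. What remains depends on $Y$, and raises three problems :

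$i)$ find an asymptotic formula for the mean square of $e^{\pi t_j/2}b_j$

$ii)$ find the main term of the numbers $b_j$ themselves

$iii)$ decide which geometric features of $Y$ these main terms record.

We treat them for $n\geq5$. Let $\mathcal Z$ be the set of closed immersed totally geodesic hypersurfaces of $Y$, each with a chosen unit normal. For $Z\in\mathcal Z$, let $|Z|$ be its volume. Let $c_Z(\psi)$ be the combination \eqref{cZ} of the means over $Z$ of $\psi$ and of its normal derivative. With $m=n-2$, we prove that
\[
\sum_{0\leq t_j\leq T}e^{\pi t_j}|b_j|^2=\Bigg(\frac{2^{n+2}\pi^2}{(3n-8)\Gamma(m)^2\Gamma(\frac m2)^2}\sum_{Z\in\mathcal Z}|Z|\,|c_Z(\psi_1)c_Z(\psi_2)|^2+o(1)\Bigg)T^{3n-8}
\]
(Theorem \ref{mean}). We also prove that
\[
b_j\ \approx\ \frac{2^{n+1}\pi^2}{\Gamma(m)\Gamma(\frac m2)^2}\ t_j^{2m-2}e^{-\pi t_j}\sum_{Z\in\mathcal Z}|Z|\,c_Z(\psi_1)\,c_Z(\psi_2)\,\overline{c_Z(\phi_j)}\ ,
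\]
in the mean square sense of Theorem \ref{factor}. At this order, triple products are thus determined by periods. The limit in the first formula defines a Hermitian form whose rank is the cardinality of $\mathcal Z$. By \cite{bfms} and \cite{mm}, a nonzero rank is infinite if and only if $Y$ is arithmetic (Corollary \ref{rank}). All these results are proved for homogeneous polynomials of any degree $k>n/(n-2)$ in fixed eigenfunctions, so they also cover higher products in dimensions $3$ and $4$.

In section 1, we continue an eigenfunction holomorphically towards the edge of its natural domain, and express the result through averages over expanding pieces of hyperplanes. In section 2, these averages are estimated in $L^{2n/(n-2)}$, with the loss of an arbitrarily small power. The tool is decoupling for the cone, which is recalled in an appendix. Section 3 is the core of the paper. It shows that large averages occur essentially only near closed hypersurfaces, and it removes the loss. In section 4, we obtain the exact boundary profile of a continued eigenfunction. The results on products follow in section 5.

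The range $k\leq n/(n-2)$, which includes triple products in dimensions $3$ and $4$, is not covered. The error terms are not effective, and when the sum over $\mathcal Z$ vanishes we do not determine the true order of growth. Totally geodesic submanifolds of higher codimension may then play a role.

Holomorphic continuation was brought to this subject by Sarnak \cite{sa} and developed in \cite{br1} and \cite{ks}. These papers give polynomial upper bounds for $e^{\pi t_j}|b_j|^2$ and its sums; for $n\geq5$, such exponents should be compared with the elementary lower bound remarked in section 1.3. Finer estimates for surfaces are in \cite{br3}, \cite{bjn}, \cite{ab}, and inverse problems for triple products are studied in \cite{ss}, \cite{gs}. That periods can force eigenfunctions to be exceptionally large goes back to \cite{rs}. Section 3 borrows from the theory of unipotent flows: the alternative between equidistribution and closed orbits (\cite{ra}, \cite{sh}), the linearization of \cite{dm}, and the closing lemmas of \cite{emv}, \cite{lmw}. The last of these also uses estimates from Euclidean harmonic analysis. Removing a small loss by treating large values separately follows the pattern of \cite{bo}.

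\section{Conformal geometry and holomorphic extension}

\subsection{Hyperplanes and quadratic polynomials}

Throughout, $n\geq3$ and
\[ m=n-2,\qquad \rho=\frac{n-1}2,\qquad p=\frac{2n}{m}\ .\]
Equip $\R^{1,n}$, with basis $e_0,\dots,e_n$, with the form $[\xi,\xi]=\xi_0^2-\xi_1^2-\dots-\xi_n^2$. The Euclidean norm is $|\xi|$ and the operator norm is $\Vert g\Vert$. Let $G=SO_0(1,n)$, let $K$ and $H$ be the stabilizers of $e_0$ and $e_n$, and let $K_H=K\cap H$. Hyperbolic space is $\mathbb H^n=Ge_0$. Let $\Gamma\subset G$ be a torsion-free cocompact lattice, $X=\Gamma\backslash G$ and $Y=X/K$. The invariant measures $dx$ on $X$ and $dz$ on its $H$-orbits come from the Riemannian volumes of $\mathbb H^n$ and $\mathbb H^{n-1}$, with $K$ and $K_H$ of mass one.

On the sphere $S$ of isotropic lines we use the chart
\[\iota(y,u)=\Big(\frac{1+|y|^2+u^2}2,\ \frac{1-|y|^2-u^2}2,\ y,\ u\Big),\qquad y\in\R^m,\ u\in\R\ .\]
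The group $H$ preserves the equator $u=0$. It contains the translations $n_y$ ($y\in\R^m$) and the dilations $a_r$ of ratio $r>0$.

For $w\in e_n^\perp=\R^{1,n-1}$, define $D_w\in\mathfrak g$ by $D_we_n=w$ and $D_w\xi=[w,\xi]e_n$ for $\xi\perp e_n$. Put $\e(w)=\exp D_w$. The $D_w$ form a complement to $\mathfrak h$, and $h\,\e(w)h^{-1}=\e(hw)$ for $h\in H$. Along the equator, $D_w$ is the vector field $w(y)\partial_u$, where $w(y)=[w,\iota(y,0)]$. We thereby identify $\R^{1,n-1}$ with the space of polynomials $a+b\cdot y+c|y|^2$. A real number $u$ is regarded as a constant polynomial, and then $\e(u)$ is the translation by $u$ in the last variable. We have
\begin{equation}\label{comm}
\e(w)\,n_ya_r=n_ya_r\,\e(\tilde w),\qquad \tilde w(y')=r^{-1}w(y+ry')\ .
\end{equation}
For $z$ in an $H$-orbit and $w$ small, the map $(z,w)\mapsto z\e(w)$ pulls $dx$ back to $J(w)\,dz\,dw$ with $J$ smooth. Since $w_0$ moves along the normal and the other coordinates rotate it, both at unit speed, $J(0)$ is the inverse of the volume of the unit sphere of $\R^n$ :
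\[J_0=J(0)=\frac{\Gamma(n/2)}{2\pi^{n/2}}\ .\]

\subsection{Closed hypersurfaces and periods}

Let $\mathcal Z$ be the set of compact $H$-orbits in $X$. The orbit of $\Gamma g$ corresponds to the hyperplane with unit normal $ge_n$, so this is the set $\mathcal Z$ of the introduction. An $H$-orbit of finite volume is compact, because the injectivity radius of $X$ is positive. Write $\langle f\rangle_Z$ for the mean of $f$ over $Z$, and $\partial_\nu$ for the normal derivative.

Let $\psi$ be a nonconstant eigenfunction on $Y$. Write its eigenvalue as $ss'$, with $s=\rho+it$ and $s'=\rho-it$. Both numbers have positive real part. Define
\begin{equation}\label{cZ}
c_Z(\psi)=\frac{\sqrt\pi\,\Gamma(\frac m2)}{2^m}\Bigg(\frac{\langle\psi\rangle_Z}{\Gamma(\frac s2)\Gamma(\frac{s'}2)}+\frac{i\,\langle\partial_\nu\psi\rangle_Z}{2\,\Gamma(\frac{s+1}2)\Gamma(\frac{s'+1}2)}\Bigg)\ ,
\end{equation}
and let $c'_Z(\psi)$ be the same expression with the sign of the second term reversed. For real $\psi$ these two numbers are conjugate. On $\mathbb C\setminus(-\infty,0]$ put
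\[\Phi_t(\zeta)=\frac{\Gamma(s)\Gamma(s')}{\Gamma(\frac n2)\Gamma(\frac m2)}\ {}_2F_1\big(s,s';\tfrac n2;1-\zeta\big)\ .\]
Then $\Phi_t(\zeta)\sim\zeta^{-m/2}$ as $\zeta\to0$.

\begin{lemma}\label{period}
Let $Z\in\mathcal Z$, $g\in G$ and $\xi=ge_0$. Then
\begin{equation}\label{per}
\langle\psi(\cdot\,g)\rangle_Z=c_Z(\psi)\,\Phi_t\Big(\frac{1+i\xi_n}2\Big)+c'_Z(\psi)\,\Phi_t\Big(\frac{1-i\xi_n}2\Big)\ .
\end{equation}
\end{lemma}

\begin{proof}
The left side is an $H$-invariant eigenfunction on $\mathbb H^n$. It is therefore a function $f(\xi_n)$ satisfying $(1+\xi_n^2)f''+n\xi_nf'+ss'f=0$, with $f(0)=\langle\psi\rangle_Z$ and $f'(0)=\langle\partial_\nu\psi\rangle_Z$. In the variable $(1\pm i\xi_n)/2$ this is the hypergeometric equation with parameters $s,s',n/2$. Gauss's evaluation at $\frac12$ and the duplication formula give
\[\Phi_t(\tfrac12)=\frac{2^{m-1}\Gamma(\frac s2)\Gamma(\frac{s'}2)}{\sqrt\pi\,\Gamma(\frac m2)},\qquad
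\Phi_t'(\tfrac12)=-\frac{2^{m+1}\Gamma(\frac{s+1}2)\Gamma(\frac{s'+1}2)}{\sqrt\pi\,\Gamma(\frac m2)}\ ,\]
so both sides have the same Cauchy data at $0$.
\end{proof}

\subsection{The holomorphic extension}

Realize the spherical principal series $\pi=\pi_{it}$ on the smooth functions homogeneous of degree $-s$ on the forward light cone. There is a continuous $G$-map $\nu$ from this space to $C^\infty(X)$ with $\nu([e_0,\cdot]^{-s})=\psi$ (see \cite{br1}, \cite{ks}). Thus $\psi(\cdot\,g)=\nu([ge_0,\cdot]^{-s})$. It follows that $r\mapsto\psi(\cdot\,\e(re_0))$ extends holomorphically to $|\Im r|<\pi/2$, with values in $C^\infty(X)$. Its value at $r=i(\pi/2-\eps)$ is
\[\psi^\eps=\nu\big([\xi^\eps,\cdot]^{-s}\big),\qquad \xi^\eps=\sin\eps\ e_0+i\cos\eps\ e_n\ .\]

The last coordinate of $g\xi^\eps$ never lies on $\pm i[1,\infty)$. So \eqref{per} continues to a formula for $\langle\psi^\eps(\cdot\,g)\rangle_Z$, with $\xi=g\xi^\eps$. For $g=\e(\eps w)$ and bounded $w$, expansion of the exponential gives
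\begin{equation}\label{zeta}
\frac{1+i\xi_n}2=\eps^2\zeta(w)+O(\eps^3),\qquad \zeta(w)=\frac14[e_0+iw,e_0+iw]\notin(-\infty,0]\ .
\end{equation}
Hence, locally uniformly in $w$,
\begin{equation}\label{meanlim}
\lim_{\eps\to0}\ \eps^m\big\langle\psi^\eps(\cdot\,\e(\eps w))\big\rangle_Z=c_Z(\psi)\,\zeta(w)^{-m/2}\ .
\end{equation}

\noindent{\bf Remark} If $c_Z(\psi)\neq0$, then \eqref{meanlim} and Jensen's inequality give $\int_X|\psi^\eps|^q\gg\eps^{n-qm}$. For $q=4$ this is $\eps^{-(3n-8)}$, which explains the exponent in the introduction. The difficulty is to show that nothing else contributes at this order.
\medskip

Let $\mathcal V$ be the closed subspace of those $v\in C^\infty(X)$ such that, for every $x$, the function $u\mapsto v(x\e(u))$ has its spectrum in $I=\{\frac12\leq|\sigma|\leq2\}$. It is stable under right translation by $\e(u)$. It is also stable under $\mathfrak g$, because $\Ad\e(u)$ is a polynomial in $u$ (of degree $2$). Let $Q=[0,1]^m$ and $\mathcal C=C^\infty(Q,\mathcal V)$. Elements of $\mathcal V$ are regarded as constant elements of $\mathcal C$.

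The letters $R,L,\Lambda$, with or without indices, denote powers of $2$ that are at least $1$. For $V\in\mathcal C$, define the \emph{expanding average}
\[B_RV(x)=\int_QV(y)(x\,n_ya_{1/R})\,dy\ .\]
All estimates for $B_RV$ will be uniform for $V$ in a bounded subset of $\mathcal C$.

\begin{proposition}\label{decomp}
For small $\eps$, uniformly on $X$,
\[\psi^\eps(x)=\int_{K_H}\sum_RR^m\,B_RV_{R,\eps}(x\ell)\,d\ell+O(1)\ ,\]
where, for every $N$, the family $(1+\eps R)^NV_{R,\eps}$ is bounded in $\mathcal C$.
\end{proposition}

\begin{proof}
The function $f_\eps=[\xi^\eps,\cdot]^{-s}$ is $K_H$-invariant, and it is uniformly smooth away from the equator. Choose $\chi\in C_c^\infty((\frac13,\frac23)^m\times\R)$ whose $K_H$-average equals $1$ near the equator. It suffices to decompose $\nu(\chi f_\eps)$.

In the chart, $[\xi^\eps,\iota]=\frac12\sin\eps\,(1+|y|^2+u^2)-iu\cos\eps$. Factoring this polynomial in $u$ gives $\chi f_\eps=\chi_\eps\cdot(\eps b_\eps(y)-iu)^{-s}$. Here $\chi_\eps$ is bounded in $C_c^\infty$, and $b_\eps$ is uniformly smooth and bounded below by a positive constant. Since
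\[(\eps b-iu)^{-s}=\frac1{\Gamma(s)}\int_0^\infty\sigma^{s-1}e^{-\eps b\sigma}e^{i\sigma u}\,d\sigma\ ,\]
the Fourier transform of $\chi f_\eps$ in $u$ satisfies
\[|\partial_y^\alpha\partial_\sigma^l\widehat{\chi f_\eps}|\ll(1+|\sigma|)^{\Re s-1-l}(1+\eps|\sigma|)^{-N}\ .\]
A dyadic partition in $\sigma$ therefore writes $\chi f_\eps$ as a bounded family of Schwartz functions plus $\sum_RR^sF_R(y,Ru)$. The $F_R$ have $u$-spectrum in $I$, and the $(1+\eps R)^NF_R$ are bounded in the Schwartz space. Schwartz functions embed continuously in the space of $\pi$.

Take $\omega\in C_c^\infty(\{|y|<\frac13\})$ of integral one, and put $G_{y'}(y,u)=\omega(y)F_R(y'+y/R,u)$. As $\pi(a_{1/R})f=R^sf(R\,\cdot)$,
\[R^sF_R(y,Ru)=R^m\int_Q\big(\pi(n_{y'}a_{1/R})G_{y'}\big)(y,u)\,dy'\ .\]
Set $V_{R,\eps}(y')=\nu(G_{y'})$.
\end{proof}

\section{A mean value estimate for expanding averages}

\subsection{The flat approximation}

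For a dyadic cube $\tau\subset Q$ with lowest corner $y_\tau$ and side $|\tau|=1/L$, put
\[h_\tau=n_{y_\tau}a_{1/L},\qquad V_\tau(y)=V(y_\tau+y/L),\qquad w_\tau(y)=w(y_\tau+y/L)\ .\]
The $V_\tau$ stay bounded when $V$ does. Let $\E_\tau$ be the mean over the cubes of a given side. For $L\leq R$,
\begin{equation}\label{mart}
B_RV(x)=\E_\tau\,B_{R/L}V_\tau(xh_\tau),\qquad \e(w/R)\,h_\tau=h_\tau\,\e(w_\tau L/R)\ .
\end{equation}
We shall compare $B_RV(x\e(w/R))$ with
\[A_RV(x,w)=\int_QV(y)\big(x\,n_ya_{1/R}\,\e(w(y))\big)\,dy\ .\]
Here $w(y)$ is a number, so $\e(w(y))$ is a translation. The two quantities are equal when $w$ is constant. The contribution of $\tau$ to the integral is $L^{-m}A_{R/L}V_\tau(xh_\tau,w_\tau)$.

\begin{lemma}\label{flat}
There are $V^\theta$, bounded in $\mathcal C$ uniformly in $\theta,R,w$, such that
\[A_RV(x,w)-B_RV(x\e(w/R))=\frac{(1+|w|)^3}R\int_0^1A_RV^\theta\big(x\e((1-\theta)w/R),\theta w\big)\,d\theta\ .\]
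In particular the left side is $O((1+|w|)^3/R)$.
\end{lemma}

\begin{proof}
Differentiate $A_RV(x\e((1-\theta)w/R),\theta w)$ in $\theta$. By \eqref{comm}, $V(y)$ is evaluated at
\[x\,n_ya_{1/R}\ \e((1-\theta)w^y)\ \e(\theta w(y)),\qquad w^y(y')=w(y+y'/R)\ .\]
The derivative in $\theta$ applies to $V(y)$ the element $\Ad\e(-\theta w(y))\,D_{w(y)-w^y}$ of $\mathfrak g$. This element and its derivatives in $y$ are $O((1+|w|)^3/R)$.
\end{proof}

\subsection{Induction on scales}

\begin{theorem}\label{lossy}
For every $\eta>0$, $\ \int_X|B_RV|^p\ll R^{-n+\eta}$.
\end{theorem}

\begin{proof}
Call $\beta\in[0,m/2)$ \emph{admissible} if $\Vert B_RV\Vert_p\ll R^{-\beta}$ on every bounded subset of $\mathcal C$. Clearly $0$ is admissible. As $pm/2=n$, we must show that all $\beta<m/2$ are. Let $\beta$ be admissible.

First,
\begin{equation}\label{cut}
\Vert A_RV(\cdot,w)\Vert_p\ll(1+|w|)^\beta R^{-\beta}\ .
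\end{equation}
To see this, take $L\asymp1+|w|$. If $L>R$ the bound is trivial. Otherwise, for $|\tau|=1/L$, the polynomials $w_\tau-w_\tau(0)$ are bounded. We have
\[A_{R/L}V_\tau(xh_\tau,w_\tau)=B_{R/L}V'\big(xh_\tau\,\e(w_\tau(0)L/R)\big)\ ,\]
where $V'(y)$ is the right translate of $V_\tau(y)$ by $\e(w_\tau(y)-w_\tau(0))$. The $V'$ are bounded in $\mathcal C$ and $dx$ is invariant, so \eqref{cut} follows.

Lemma \ref{flat} and \eqref{cut} give
\begin{equation}\label{compare}
\big|\,\Vert A_RV(\cdot,w)\Vert_p-\Vert B_RV\Vert_p\,\big|\ll(1+|w|)^{m+3}R^{-\beta-1}\ .
\end{equation}

Now let $L\asymp R^\theta$ with $\theta=1/(4m+14)$. For each $x$, apply Theorem A\ref{dec} to $f(y,u)=V(y)(xn_ya_{1/R}\e(u))$. Take the $L^p$ norm in $x$ and use Minkowski's inequality. Let $\Vert\cdot\Vert$ be the $L^p$ norm in $(x,w)$, where $w$ carries the probability measure proportional to $|\omega_L|^pdw$. We obtain
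\[\Vert A_RV(x,w)\Vert\ll L^{\eta-m/2}\max_\tau\Vert A_{R/L}V_\tau(x,w_\tau)\Vert\ .\]
We have $|w_\tau|\ll|w|$ and $\Vert(1+|w|)^{m+3}\Vert\ll L^{2m+6}\ll R^{1/2}/L$. Applying \eqref{compare} on both sides therefore yields
\[\Vert B_RV\Vert_p\ll L^{\eta-m/2}(R/L)^{-\beta}+R^{-\beta-1/2}\ .\]
So every nonnegative number less than $\beta+\theta(m/2-\beta)$ is admissible. Iterating gives the theorem.
\end{proof}

\section{Large values of expanding averages}

\subsection{Special points}

For $D\geq2$, call $z=\Gamma g$ \emph{$D$-special} if the elements of $g^{-1}\Gamma g\cap H$ of norm at most $D$ have $\R e_n$ as their space of common fixed vectors. Let $\Sigma(D)$ be the set of such points. Then $\Sigma(D)h\subset\Sigma(D\Vert h\Vert^2)$ for $h\in H$. Taking $g$ in a compact set shows that $\Sigma(D)$ meets only finitely many $H$-orbits. These orbits need not be closed. Their subsets are measured with $dz$.

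As $n\geq3$, the lattice $\Gamma$ is locally rigid. After conjugation we may assume that its matrices have entries in a number field (\cite{rag}, chapters VI and VII).

\begin{lemma}\label{liou}
There is a constant $C$ with the following property. Let $\mathcal S\subset\Gamma$ be a nonempty set of elements of norm at most $D$, where $D\geq2$, and let $E$ be its space of fixed vectors. Then
\[\mathrm{dist}(\xi,E)\leq D^C\max_{\gamma\in\mathcal S}|\gamma\xi-\xi|\qquad(\xi\in\R^{1,n})\ .\]
\end{lemma}

\begin{proof}
Since $\Gamma$ is cocompact, elements of $\mathcal S$ have word length $O(\log D)$. Their entries thus have denominators and Galois conjugates of size $D^{O(1)}$. Among the rows of the matrices $\gamma-1$, choose independent ones that cut out $E$. They have a nonzero maximal minor, and taking its norm to $\mathbb Q$ shows that its modulus is at least $D^{-O(1)}$. Cramer's rule concludes.
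\end{proof}

\begin{lemma}\label{sep}
There is $C_0\geq1$ such that $(z,w)\mapsto z\e(w)$ is injective on $\Sigma(D)\times\{|w|\leq D^{-C_0}\}$ for all $D\geq2$. Consequently $\Sigma(D)$ has measure $O(D^{nC_0})$.
\end{lemma}

\begin{proof}
Let $z\e(w)=z'\e(w')=\Gamma g$, with $g$ in a fixed compact set. The lines through $\xi=g\e(-w)e_n$ and $\xi'=g\e(-w')e_n$ are the fixed spaces of two sets of elements of $\Gamma$ of norm $O(D)$. Every element of their union moves $\xi$ by $O(D^{1-C_0})$. If $C_0$ is large, the union has a nonzero fixed vector by Lemma \ref{liou}. Hence $\xi=\xi'$, and so $w=w'$ and $z=z'$. The last assertion follows by comparing with the volume of $X$.
\end{proof}

From now on $\kappa=1/(10nC_0)$. Thus $\Sigma(R^\kappa)$ has measure $O(R^{1/10})$. For the rest of the section, $V$ ranges over a fixed bounded set stable under $V\mapsto V_\tau$.

\subsection{A closing lemma}

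\begin{proposition}\label{closing}
There is $\delta\in(0,\frac1{10}]$ such that, for large $R$, the inequality $|B_RV(x)|\geq R^{-\delta}$ implies
\[x=z\,\e(w/R),\qquad z\in\Sigma(R^\kappa),\qquad|w|\leq R^{1/2}\ .\]
\end{proposition}

\begin{proof}
Let $L\asymp R^{\kappa'}$ with $\kappa'>0$ small, and let $R'=R/L$. The number $\delta$ will be small in terms of $\kappa'$.

\subsubsection*{Step 1 : many large values at a smaller scale}

By \eqref{mart}, some cube $\tau_1$ of side $\asymp R^{-2\delta}$ satisfies $|B_{R|\tau_1|}V_{\tau_1}(xh_{\tau_1})|\geq R^{-\delta}$. On $\tau_1$, $V$ differs uniformly by $O(R^{-2\delta})$ from $v=V(y_{\tau_1})$. Since $v$ is bounded, a proportion $\gg R^{-\delta}$ of the cubes $\tau\subset\tau_1$ of side $1/L$ satisfy
\[|B_{R'}v(xh_\tau)|\geq\tfrac12R^{-\delta}\ .\]
Call these cubes \emph{large}. There are at least $L^mR^{-O(\delta)}$ of them.

\subsubsection*{Step 2 : many returns}

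For $h\in H$ near $1$ and $|w|\leq1$,
\[|B_{R'}v(x'h\,\e(w/R'))-B_{R'}v(x')|\ll\Vert h-1\Vert+|w|\ .\]
The dependence on $w$ comes from \eqref{comm}. For $h$, write $hn_y=n_{h(y)}b$, where $b$ fixes the origin of the chart. Both $b$ and $a_{R'}ba_{1/R'}$ are within $O(\Vert h-1\Vert)$ of $1$, and it remains to change the variable $y$ to $h(y)$.

Let $\Omega$ be the set of the $h\,\e(w/R')$ with $\Vert h-1\Vert,|w|\leq R^{-2\delta}$. For a large cube $\tau$, we have $|B_{R'}v|\geq\frac14R^{-\delta}$ on the box $xh_\tau\Omega$, whose measure is at least $R'^{-n}R^{-O(\delta)}$. By Theorem \ref{lossy}, a disjoint family of such boxes has at most $R^{O(\delta)}$ members. Take a maximal one. If $\delta$ is small enough, one of its members $xh_{\tau_0}\Omega$ meets $xh_\tau\Omega$ for at least $L^{m-1/4}$ cubes $\tau$.

Write $x=\Gamma g$ with $g$ in a fixed compact set, and let $\xi=ge_n$. For each of these cubes there is $\gamma_\tau\in\Gamma$ such that $\gamma_\tau gh_{\tau_0}\Omega$ meets $gh_\tau\Omega$. Since $\Vert h_\tau\Vert\ll L$ and $H$ fixes $e_n$,
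\[\Vert\gamma_\tau\Vert\ll L^2,\qquad|\gamma_\tau\xi-\xi|\ll L^4/R\ .\]
Moreover $\gamma_\tau$ sends the point $o=gh_{\tau_0}e_0$ of $\mathbb H^n$ to within bounded distance of $gh_\tau e_0$. The points $gh_\tau e_0$ are uniformly separated, and they lie within $\log L+O(1)$ of $ge_0$. Hence the set $\mathcal S$ of the $\gamma_\tau$ has $\gg L^{m-1/4}$ elements.

\subsubsection*{Step 3 : an exactly fixed hyperplane}

Let $E$ be the fixed space of $\mathcal S$. By Lemma \ref{liou}, it contains a vector $\xi'$ with $[\xi',\xi']=-1$ and $|\xi'-\xi|\leq L^{O(1)}/R$. The nontrivial elements of $\Gamma$ are loxodromic, so $E$ is negative definite. Thus $\mathbb H^n\cap E^\perp$ is a totally geodesic subspace of dimension $n-\dim E$, preserved by $\mathcal S$.

Let $o'$ be the nearest point to $o$ in this subspace. The nearest point projection commutes with $\mathcal S$ and does not increase distances. So the points $\gamma o'$, $\gamma\in\mathcal S$, lie in a ball of radius $\log L+O(1)$ of the subspace. They are uniformly separated, because $Y$ is compact. If $\dim E\geq2$, there are $O(L^{m-1}\log L)$ of them, a contradiction.

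Hence $E=\R\xi'$. Write $\xi'=g\,\e(-w/R)e_n$ with $|w|\leq L^{O(1)}$. Then $z=x\e(-w/R)$ is $O(L^2)$-special. It remains to choose $\kappa'$ small enough.
\end{proof}

\subsection{Descent to a fixed scale}

The bound $R^\kappa$ in Proposition \ref{closing} grows with $R$. The next statement replaces it by a bound which depends only on the size of the average.

\begin{proposition}\label{descent}
Let $R_0\leq R$ with $R_0$ large. Let $x=z\e(w/R)$ with $z\in\Sigma(R^{2\kappa})$ and $|w|\leq R^{1/2}$. For $|\tau|=R_0/R$, let $\chi_\tau=1$ if $zh_\tau\in\Sigma(R_0^\kappa)$ and $|w_\tau|\leq R_0^{1/2}$, and let $\chi_\tau=0$ otherwise. Then
\[|B_RV(x)|\leq R_0^{-\delta}+\E_\tau\,\chi_\tau\,|B_{R_0}V_\tau(xh_\tau)|\ .\]
\end{proposition}

\begin{proof}
By \eqref{mart}, the numbers $M(\tau)=B_{R|\tau|}V_\tau(xh_\tau)$ form a martingale on the dyadic cubes of side at least $R_0/R$. Stop it at the first cube where $|M|<R_0^{-\delta}$. The stopped cubes contribute at most $R_0^{-\delta}$. So it suffices to show that $\chi_\tau=1$ at the end of every chain of cubes which is never stopped.

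For each cube $\tau'$ of such a chain, Proposition \ref{closing} applies at the scale $R'=R|\tau'|\geq R_0$. It gives $xh_{\tau'}=z'\e(w'/R')$ with $z'\in\Sigma(R'^\kappa)$ and $|w'|\leq R'^{1/2}$. We claim that $z'=zh_{\tau'}$ and $w'=w_{\tau'}$. Indeed, $xh_{\tau'}=zh_{\tau'}\e(w_{\tau'}/R')$ as well. In this expression $zh_{\tau'}\in\Sigma(R'^{2\kappa})$ and $|w_{\tau'}|\ll R'^{1/2}$. This holds by hypothesis for $\tau'=Q$, and it follows from the claim for the parent cube otherwise. Lemma \ref{sep} then proves the claim for $\tau'$. At the last cube, the claim says that $\chi_\tau=1$.
\end{proof}

\begin{corollary}\label{crude}
Let $\Lambda\leq R$ with $\Lambda$ large. If $|B_RV(x)|\geq2\Lambda^{-\delta}$, then $x=z\e(w/R)$ with $|w|\leq\Lambda$ and $z$ in
\[\Sigma_{R,\Lambda}=\big\{z\in\Sigma(R^\kappa)\ :\ \E_\tau\,1_{\Sigma(\Lambda^\kappa)}(zh_\tau)\geq c\Lambda^{-\delta}\big\}\ .\]
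Here $|\tau|=\Lambda/R$ and $c>0$ is a constant. The set $\Sigma_{R,\Lambda}$ has measure at most $\Lambda$.
\end{corollary}

\begin{proof}
Propositions \ref{closing} and \ref{descent} give $\E_\tau\chi_\tau\geq c\Lambda^{-\delta}$, so $z\in\Sigma_{R,\Lambda}$. Also $|w(y)|\ll\Lambda^{1/2}$ on a subset of $Q$ of measure at least $c\Lambda^{-\delta}$. The Remez inequality for quadratic polynomials gives $|w|\ll\Lambda^{1/2+2\delta}$. Finally, by the invariance of $dz$ and Markov's inequality, $\Sigma_{R,\Lambda}$ has measure $O(\Lambda^{\delta+1/10})$.
\end{proof}

\subsection{Removal of the loss}

\begin{theorem}\label{weak}
For every $p'>p$, uniformly in $R$ and in $0<\lambda\leq1$,
\[\meas\{x\in X:\ |B_RV(x)|\geq\lambda\}\ll\lambda^{-p'}R^{-n}\ .\]
\end{theorem}

\begin{proof}
We may assume that $\lambda=2\Lambda^{-\delta}$ with $\Lambda$ large. If $R$ is at most a fixed power of $\Lambda$, Theorem \ref{lossy} suffices. So assume that $R$ exceeds a sufficiently large power of $\Lambda$. By Corollary \ref{crude}, it is enough to prove, for every $\eta>0$, that
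\[\mathcal I=\int_{\Sigma_{R,\Lambda}}\int_{|w|\leq\Lambda}|B_RV(z\e(w/R))|^p\,dw\,dz\ll\Lambda^\eta\ .\]
The domain has measure $O(\Lambda^{n+1})$, so errors $O(\Lambda^{-n-1})$ in $B_RV$ are harmless.

\subsubsection*{Step 1 : reduction to constant displacements}

Let $L=\Lambda^{n+2}$. For $y$ in a cube $\tau$ of side $1/L$, put
\[f_z(y,u)=B_{R/L}V_\tau\big(zh_\tau\,\e(uL/R)\big)\ .\]
This is the mean of $V(y')(zn_{y'}a_{1/R}\e(u))$ over $y'\in\tau$. It is bounded, with $u$-spectrum in $I$. For $|w|\leq\Lambda$, the polynomial $w$ varies by $O(\Lambda/L)$ on $\tau$. So Lemma \ref{flat} gives
\[B_RV(z\e(w/R))=\int_Qf_z(y,w(y))\,dy+O(\Lambda^{-n-1})\ .\]
By Corollary A\ref{smooth},
\[\mathcal I\ll1+\Lambda^\eta\int_{\Sigma_{R,\Lambda}}\int_Q\int_{|u|\leq C_1\Lambda}|f_z(y,u)|^p\,du\,dy\,dz\ .\]

\subsubsection*{Step 2 : descent}

Choose $R_1\asymp\Lambda^{(n+1)/\delta}$. Since $R$ is large, $zh_\tau\in\Sigma((R/L)^{2\kappa})$ for $z\in\Sigma_{R,\Lambda}$. So Proposition \ref{descent} applies to $f_z(y,u)$, from the scale $R/L$ down to $R_1$. Its error term $R_1^{-\delta}\ll\Lambda^{-n-1}$ is harmless, and the constant polynomial $u$ is unchanged by the descent. Jensen's inequality and the invariance of $dz$ under $H$ give
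\[\mathcal I\ll1+\Lambda^\eta\sup_{V'}\int_{\Sigma(R_1^\kappa)}\int_{|u|\leq C_1\Lambda}|B_{R_1}V'(z\e(u/R_1))|^p\,du\,dz\ ,\]
where $V'$ ranges over our bounded set. The scale $R$ has disappeared.

\subsubsection*{Step 3 : return to the measure of $X$}

The last integrand is $|A_{R_1}V'(z,u)|^p$. The function $w\mapsto A_{R_1}V'(z,w)$ is bounded and has its spectrum in a fixed compact set. It therefore equals its convolution with a fixed Schwartz function. For a constant $C_2$ and every $N$, it follows that
\[\int_{|u|\leq C_1\Lambda}|A_{R_1}V'(z,u)|^p\,du\ll\int_{|w|\leq C_2\Lambda}|A_{R_1}V'(z,w)|^p\,dw+\Lambda^{-N}\ .\]
Use Lemma \ref{flat} to replace $A_{R_1}V'(z,w)$ by $B_{R_1}V'(z\e(w/R_1))$. After integration in $z$, the errors are $O\big(R_1^{1/10}(\Lambda^{-N}+\Lambda^{n+3p}R_1^{-p})\big)$, which is $O(1)$ for large $N$. By Lemma \ref{sep}, the points $z\e(w/R_1)$ are distinct. Hence, by Theorem \ref{lossy},
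\[\mathcal I\ll\Lambda^\eta\Big(1+R_1^n\sup_{V'}\int_X|B_{R_1}V'|^p\Big)\ll(\Lambda R_1)^\eta\ .\]
As $R_1$ is comparable to a fixed power of $\Lambda$ and $\eta$ is arbitrary, the theorem follows.
\end{proof}

For a finite set $\mathcal F\subset\mathcal Z$, let $\mathcal N(\mathcal F,r)$ be the set of points $z\e(w)$ with $z\in Z\in\mathcal F$ and $|w|\leq r$. It is invariant under $K_H$.

\begin{theorem}\label{conc}
Let $q>p$. Then $\int_X|B_RV|^q\ll R^{-n}$. For every $\eta>0$ there are a finite set $\mathcal F\subset\mathcal Z$ and a number $\Lambda$ such that, for large $R$,
\[\int_{X\setminus\mathcal N(\mathcal F,\Lambda/R)}|B_RV|^q\leq\eta R^{-n}\ .\]
\end{theorem}

\begin{proof}
The functions $B_RV$ are uniformly bounded. Theorem \ref{weak} with $p<p'<q$ gives the first assertion. It also shows that the set where $|B_RV|<2\Lambda^{-\delta}$ contributes at most $\frac\eta2R^{-n}$ if $\Lambda$ is large. Fix such a $\Lambda$.

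The set $\Sigma_{R,\Lambda}$ lies in the finitely many orbits which meet $\Sigma(\Lambda^\kappa)$. Let $\mathcal F$ consist of the compact ones. By Corollary \ref{crude}, it remains to show that the measure of $\Sigma_{R,\Lambda}\cap Z$ tends to $0$ as $R\to\infty$, for each of the other orbits $Z$.

Such an orbit has infinite volume, so $L^2(Z)$ has no nonzero $H$-invariant vector. Let $f\in L^2(Z)$ be the indicator function of $\Sigma(\Lambda^\kappa)\cap Z$, and let $L=R/\Lambda$. Then
\[\Vert\E_\tau f(\cdot\,h_\tau)\Vert_2^2=\E_\tau\E_{\tau'}\big\langle f(\cdot\,n_{L(y_\tau-y_{\tau'})}),f\big\rangle\ .\]
This tends to $0$ by the Howe--Moore theorem \cite{hm}. Chebyshev's inequality concludes.
\end{proof}

\section{The boundary profile of an eigenfunction}

\begin{theorem}\label{profile}
Let $\psi$ be a nonconstant eigenfunction and let $q>p$. The following hold as $\eps\to0$.
\medskip

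$i)$ The functions $\eps^m\psi^\eps$ are uniformly bounded, and $\int_X|\eps^m\psi^\eps|^q\ll\eps^n$.

$ii)$ For every $\eta>0$ there are a finite set $\mathcal F\subset\mathcal Z$ and a number $\Lambda$ such that the integral of $|\eps^m\psi^\eps|^q$ outside $\mathcal N(\mathcal F,\Lambda\eps)$ is at most $\eta\eps^n$.

$iii)$ For every $Z\in\mathcal Z$ and every $w$, the function $z\mapsto\eps^m\psi^\eps(z\e(\eps w))$ converges in $L^2(Z)$ to the constant $c_Z(\psi)\zeta(w)^{-m/2}$.
\end{theorem}

\begin{proof}
Multiply Proposition \ref{decomp} by $\eps^m$. The term of index $R$ is uniformly $O((\eps R)^m(1+\eps R)^{-N})$. By Theorem \ref{conc}, its norm in $L^q(\eps^{-n}dx)$ is $O((\eps R)^{m-n/q}(1+\eps R)^{-N})$. The remainder has norm $O(\eps^{m-n/q})$. As $m>n/q$, this proves $i)$. It also shows that, in $ii)$ and $iii)$, we need only consider the boundedly many terms with $\eps R$ in a fixed compact subset of $(0,\infty)$. Then $ii)$ follows from Theorem \ref{conc}.

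For $iii)$, the mean over $Z$ is given by \eqref{meanlim}. We show that each term is asymptotically constant on $Z$. We have $z\e(\eps w)\ell=z\ell\,\e(w'/R)$, where $w'=\eps R\,\ell^{-1}w$ is bounded. By Lemma \ref{flat}, $B_RV(z\ell\,\e(w'/R))=B_RV'(z\ell)+O(1/R)$, where $V'(y)$ is the right translate of $V(y)$ by $\e(w'(y))$. Let $v_y$ be the restriction of $V'(y)$ to $Z$, minus its mean. These functions stay in a compact subset of $L^2(Z)$. The squared distance from $B_RV'$ to the constants in $L^2(Z)$ is
\[\int_Q\int_Q\big\langle v_y(\cdot\,n_{R(y-y')}),v_{y'}\big\rangle\,dy\,dy'\ ,\]
and this tends to $0$ uniformly, by the Howe--Moore theorem.
\end{proof}

Distinct compact orbits are disjoint submanifolds of $X$. So $i)$ and $iii)$ give, for each finite set of orbits, a bound independent of the set. This yields a quantitative equidistribution statement which needs no arithmetic hypothesis.

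\begin{corollary}
For $q>2n/(n-2)$, $\ \sum_{Z\in\mathcal Z}|Z|\,|c_Z(\psi)|^q<\infty$.
\end{corollary}

\section{Application to products of eigenfunctions}

Let $\psi_1,\dots,\psi_l$ be nonconstant eigenfunctions on $Y$, and let $P$ be a homogeneous polynomial in $l$ variables, of degree
\[k>\frac n{n-2}\ .\]
Put
\[F=P(\psi_1,\dots,\psi_l),\qquad b_j=\int_YF\phi_j,\qquad P_Z=P\big(c_Z(\psi_1),\dots,c_Z(\psi_l)\big)\ .\]
Triple products are the case $F=\psi_1\psi_2$, $n\geq5$. We write $a=km/2$, so that $a>n/2$.

\subsection{The continued product}

Let $F^\eps=P(\psi_1^\eps,\dots,\psi_l^\eps)$ and $W(w)=\zeta(w)^{-a}$. Riesz's formula \cite{ri} for the forward cone $\Omega_+\subset\R^{1,n-1}$ reads
\begin{equation}\label{riesz}
W(w)=\frac2{\pi^{m/2}\Gamma(a)\Gamma(a-\frac m2)}\int_{\Omega_+}e^{-[\xi,e_0+iw]}\,[\xi,\xi]^{a-n/2}\,d\xi\ .
\end{equation}
Plancherel's theorem and a second use of this formula give
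\begin{equation}\label{normW}
J_0\Vert W\Vert_2^2=\frac{2^n\pi\,\Gamma(\frac n2)\,\Gamma(2a-\frac n2)\,\Gamma(2a-m-1)}{\Gamma(a)^2\,\Gamma(a-\frac m2)^2}\ .
\end{equation}
For $f\in C_c(\R^{1,n-1})$, $Z\in\mathcal Z$ and small $\eps$, define $f_Z^\eps$ near $Z$ by $f_Z^\eps(z\e(\eps w))=\eps^{-n/2}f(w)$, and extend it by $0$.

\begin{proposition}\label{L2}
The sum $\mathfrak S=\sum_{Z\in\mathcal Z}|Z|\,|P_Z|^2$ is finite. For every finite $\mathcal F\subset\mathcal Z$,
\begin{multline*}
\lim_{\eps\to0}\Big\Vert\eps^{km-n/2}F^\eps-\sum_{Z\in\mathcal F}P_Zf_Z^\eps\Big\Vert^2_{L^2(X)}\\
=J_0\Vert W-f\Vert_2^2\sum_{Z\in\mathcal F}|Z|\,|P_Z|^2+J_0\Vert W\Vert_2^2\sum_{Z\notin\mathcal F}|Z|\,|P_Z|^2\ .
\end{multline*}
\end{proposition}

\begin{proof}
Apply Theorem \ref{profile} with $q=2k>p$. By H\"older's inequality, $\eps^{km-n/2}F^\eps$ is bounded in $L^2(X)$, and its norm outside $\mathcal N(\mathcal F',\Lambda\eps)$ is arbitrarily small if $\mathcal F'\supset\mathcal F$ and $\Lambda$ are large. For each $Z\in\mathcal F'$, the bounded functions $\eps^{km}F^\eps(z\e(\eps w))$ converge to $P_ZW(w)$ in $L^2(Z\times\{|w|\leq\Lambda\})$. Compute the integral over $\mathcal N(\mathcal F',\Lambda\eps)$ in these coordinates, and then let $\mathcal F'$ and $\Lambda$ increase.
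\end{proof}

The $\phi_j$ generate mutually orthogonal subrepresentations of $L^2(X)$. The projections onto them commute with $G$, hence with holomorphic continuation. So $F^\eps=\sum b_j\phi_j^\eps$, an orthogonal sum. The spherical function of $\phi_j$ is ${}_2F_1(\rho+it_j,\rho-it_j;\frac n2;-\sinh^2\frac r2)$, and continuing it to $r=i(\pi-2\eps)$ gives
\begin{equation}\label{normphi}
\Vert\phi_j^\eps\Vert^2={}_2F_1\big(\rho+it_j,\rho-it_j;\tfrac n2;\cos^2\eps\big)\ .
\end{equation}
For real $t$ we write this series as
\begin{equation}\label{series}
{}_2F_1\big(\rho+it,\rho-it;\tfrac n2;z\big)=\frac{\Gamma(\frac n2)}{|\Gamma(\rho+it)|^2}\sum_{r\geq0}\omega_r\,G_r(t)\,z^r\ ,
\end{equation}
where
\[\omega_r=\frac{\Gamma(r+\rho)^2}{\Gamma(r+\frac n2)\,r!}\sim r^{m/2-1},\qquad G_r(t)=\prod_{r'\geq r}\Big(1+\frac{t^2}{(r'+\rho)^2}\Big)^{-1}\ .\]
The numbers $G_r(t)$ increase with $r$. As $r\to\infty$, $G_r(\mu\sqrt r)\to e^{-\mu^2}$ locally uniformly in $\mu$. Keeping only the factors with $r'<2r$ shows that $G_r(\mu\sqrt r)\ll_N(1+\mu)^{-N}$ for $r$ large in terms of $N$.

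\subsection{The mean square}

\begin{theorem}\label{mean}
As $T\to\infty$,
\[T^{n-2km}\sum_{0\leq t_j\leq T}e^{\pi t_j}|b_j|^2\ \longrightarrow\ \frac{2^{n+2}\pi^2}{(2km-n)\,\Gamma(a)^2\,\Gamma(a-\frac m2)^2}\sum_{Z\in\mathcal Z}|Z|\,|P_Z|^2\ .\]
\end{theorem}

\begin{proof}
Put $d=2a-n/2$ and $\gamma=d-m/2=2a-m-1>0$. Proposition \ref{L2} with $\mathcal F=\emptyset$ gives
\[\sum_j|b_j|^2\Vert\phi_j^\eps\Vert^2=\big(J_0\Vert W\Vert_2^2\,\mathfrak S+o(1)\big)\eps^{-2d}\ .\]
The finitely many nonreal $t_j$ contribute $O(\eps^{-m})$ and may be dropped. Let $\beta_j=|b_j|^2/|\Gamma(\rho+it_j)|^2$ and $S_r=\sum_j\beta_jG_r(t_j)$. By \eqref{normphi} and \eqref{series}, the left side becomes $\Gamma(\frac n2)\sum_r\omega_rS_r\cos^{2r}\eps$. The sequence $S_r$ is increasing. So Karamata's theorem for power series (see \cite{ko}) and \eqref{normW} give
\[S_r=\big(\Gamma(\gamma)\,\mathfrak c+o(1)\big)r^\gamma,\qquad\mathfrak c=\frac{2^n\pi\,\mathfrak S}{\Gamma(a)^2\Gamma(a-\frac m2)^2}\ .\]
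Since $G_r(t)\gg1$ for $t\leq\sqrt r$, this implies $\sum_{t_j\leq T}\beta_j\ll T^{2\gamma}$. The properties of $G_r$ then allow us to replace $G_r(t_j)$ by $e^{-t_j^2/r}$ in $S_r$, with error $o(r^\gamma)$. Karamata's theorem for Laplace transforms yields
\[\sum_{0\leq t_j\leq T}\beta_j=\big(\mathfrak c/\gamma+o(1)\big)T^{2\gamma}\ .\]
Finally $|\Gamma(\rho+it)|^2\sim2\pi t^me^{-\pi t}$. Partial summation gives the limit $4\pi\mathfrak c/(2\gamma+m)$, and $2\gamma+m=2km-n$.
\end{proof}

\subsection{Factorization through periods}

For a finite set $\mathcal F\subset\mathcal Z$ and $t_j>0$, define
\[b_j(\mathcal F)=\frac{2^{n+1}\pi^2\ t_j^{km-2}\,e^{-\pi t_j}}{\Gamma(\frac m2)\,\Gamma(a)\,\Gamma(a-\frac m2)}\ \sum_{Z\in\mathcal F}|Z|\,P_Z\,\overline{c_Z(\phi_j)}\ .\]

\begin{theorem}\label{factor}
There is a constant $C$, depending only on $n$ and $k$, such that
\[\limsup_{T\to\infty}\ T^{n-2km}\sum_{T<t_j\leq2T}e^{\pi t_j}\,|b_j-b_j(\mathcal F)|^2\leq C\sum_{Z\notin\mathcal F}|Z|\,|P_Z|^2\ .\]
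The right side tends to $0$ as $\mathcal F$ exhausts $\mathcal Z$.
\end{theorem}

\begin{proof}
Take $\eps=1/T$ and put $\mu_j=\eps t_j\in[1,2]$. For $\Re\zeta>0$, the series \eqref{series} is a Riemann sum, and gives
\[\eps^m\,\Phi_{\mu/\eps}(\eps^2\zeta)\longrightarrow\Psi_\mu(\zeta)=\frac1{\Gamma(\frac m2)}\int_0^\infty r^{m/2-1}e^{-r\zeta-\mu^2/r}\,dr\ .\]
The rescaled hypergeometric equation converges to $\zeta f''+\frac n2f'=\mu^2f$. So the convergence extends to $\mathbb C\setminus(-\infty,0]$, locally uniformly in $\zeta$ and uniformly for $\mu\in[1,2]$. In particular, by \eqref{normphi},
\begin{equation}\label{asnorm}
\Vert\phi_j^\eps\Vert^2\sim\frac{\Gamma(\frac n2)\Gamma(\frac m2)}{2\pi}\ e^{\pi t_j}\,\mu_j^{-m}\,\Psi_{\mu_j}(1)\asymp e^{\pi t_j}\ .
\end{equation}

Put $\widehat f(\mu)=\int f(w)\overline{\Psi_\mu(\zeta(w))}\,dw$. Apply \eqref{per} and \eqref{zeta} to $\phi_j$. The second term of \eqref{per} is $O(|c_Z(\phi_j)|\,t_j^me^{-\pi t_j})$, so
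\begin{equation}\label{pair}
\langle f_Z^\eps,\phi_j^\eps\rangle=J_0\,|Z|\,\overline{c_Z(\phi_j)}\ \eps^{n/2-m}\big(\widehat f(\mu_j)+o(1)\big)\ .
\end{equation}
If $f$ is a narrow positive bump at $0$, then $\widehat f$ does not vanish on $[1,2]$. Bessel's inequality then gives
\begin{equation}\label{kuz}
\sum_{T<t_j\leq2T}e^{-\pi t_j}|c_Z(\phi_j)|^2\ll_Z\eps^{2m-n}\ .
\end{equation}

By a classical formula for the $K$-Bessel function, $\Psi_\mu(\frac14[\eta,\eta])$ is, for $\Re\eta\in\Omega_+$, the integral of $e^{-[\xi,\eta]}$ against a positive invariant measure on the sheet $\{\xi\in\Omega_+:[\xi,\xi]=\mu^2\}$. In particular $\Psi_\mu\circ\zeta$ is bounded. Insert in \eqref{riesz} smooth cutoffs, compactly supported in $\Omega_+$ and increasing to $1$. Then truncate the resulting Schwartz functions far enough out. We obtain functions $f\in C_c$ which tend to $W$ in $L^2$. By Parseval's formula, their transforms $\widehat f$ tend uniformly on $[1,2]$ to
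\[\widehat W(\mu)=\frac{2\,(2\pi)^n}{\pi^{m/2}\Gamma(a)\Gamma(a-\frac m2)}\ \mu^{km-n}\,\Psi_\mu(1)\ .\]

By Bessel's inequality, the squared norm in Proposition \ref{L2} is at least
\[\sum_{T<t_j\leq2T}\Vert\phi_j^\eps\Vert^2\ \Big|\,\eps^{km-n/2}b_j-\sum_{Z\in\mathcal F}P_Z\frac{\langle f_Z^\eps,\phi_j^\eps\rangle}{\Vert\phi_j^\eps\Vert^2}\Big|^2\ .\]
Insert \eqref{asnorm} and \eqref{pair}. If $\widehat f$ is replaced by $\widehat W$ and the error terms are dropped, the inner sum becomes exactly $\eps^{km-n/2}b_j(\mathcal F)$. By \eqref{kuz}, this changes the square root of the whole expression by $O_{\mathcal F,F}(\sup_{[1,2]}|\widehat f-\widehat W|)+o(1)$. Let $T\to\infty$, and then let $f\to W$.
\end{proof}

\noindent{\bf Remark} In particular, the $\phi_j$ with $c_Z(\phi_j)=0$ for all $Z$ contribute nothing to the limit in Theorem \ref{mean}.

\subsection{Counting hypersurfaces}

Fix $k>n/(n-2)$. The limit in Theorem \ref{mean} is a Hermitian form $\mathfrak Q$ on the space of homogeneous polynomials of degree $k$ in variables indexed by the nonconstant $\phi_j$. It is defined from the eigenvalues and the integrals of products of eigenfunctions alone.

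\begin{corollary}\label{rank}
The rank of $\mathfrak Q$ is the cardinality of $\mathcal Z$. Hence :
\medskip

$i)$ $\mathfrak Q=0$ if and only if $Y$ has no closed immersed totally geodesic hypersurface

$ii)$ if $\mathfrak Q\neq0$, then $Y$ is arithmetic if and only if $\mathfrak Q$ has infinite rank.
\end{corollary}

\begin{proof}
We must show that the linear forms $P\mapsto P_Z$ are independent. By taking $k$-th powers of a dual family, it suffices to show that the $c_Z$ are independent on the span of the nonconstant $\phi_j$.

Suppose that a finite sum $\sum\alpha_Zc_Z$ vanishes there. Consider the distributions $u_0=\sum\alpha_Z\langle\,\cdot\,\rangle_Z$ and $u_1=\sum\alpha_Z\langle\partial_\nu\,\cdot\,\rangle_Z$ on $Y$. By \eqref{cZ}, $u_0+iMu_1$ is smooth, where $M$ is a function of $\Delta$. By Stirling's formula, $M$ is a pseudodifferential operator with the same principal symbol as $(1-\Delta)^{-1/2}$. Near a point lying on just one local sheet of the hypersurfaces involved, $u_0+iMu_1$ is a conormal distribution. Its principal symbol on the two conormal rays is $2\alpha_Z/|Z|$, for the elements $Z\in\mathcal Z$ given by the two unit normals of the sheet. Hence all $\alpha_Z$ vanish.

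Assertion $i)$ follows. If $\mathcal Z$ is infinite, then $Y$ is arithmetic, by \cite{bfms} (and \cite{mm} for $n=3$). If $Y$ is arithmetic, the commensurator of $\Gamma$ is dense in $G$, and it produces infinitely many closed hypersurfaces from one.
\end{proof}

\section*{Appendix : Decoupling for the cone}

\subsection*{A.1 The theorem of Bourgain and Demeter}

We use the following result (\cite{bd}, Theorem 1.2). Cover a fixed truncated light cone in $\R^n$ by sectors of aperture $1/L$ with bounded overlap. Let $f_\tau$ have its Fourier transform supported in the $O(L^{-2})$-neighbourhood of the sector $\tau$. Then, for $p=2n/(n-2)$ and every $\eta>0$,
\[\Big\Vert\sum_\tau f_\tau\Big\Vert_p\ll L^\eta\Big(\sum_\tau\Vert f_\tau\Vert_p^2\Big)^{1/2}\ .\]

For a bounded function $f$ on $Q\times\R$, continuous in $u$, put
\[\mathcal Af(w)=\int_Qf(y,w(y))\,dy\ .\]
Fix a Schwartz function $\omega$ on $\R^{1,n-1}$ with compactly supported Fourier transform, such that $|\omega|\geq1$ on the unit ball. Let $\omega_L(w)=\omega(w/L^2)$.

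\begin{theoremA}\label{dec}
If the $u$-spectrum of $f$ lies in $I'=\{\frac14\leq|\sigma|\leq4\}$, then
\[\Vert\omega_L\,\mathcal Af\Vert_p\ll L^\eta\Big(\sum_{|\tau|=1/L}\Vert\omega_L\,\mathcal A(1_\tau f)\Vert_p^2\Big)^{1/2}\ .\]
\end{theoremA}

\begin{proof}
Write $w(y)=a+b\cdot y+c|y|^2$. In the coordinates dual to $(a,b,c)$, the spectrum of $\mathcal A(1_\tau f)$ lies in $\{\sigma(1,y,|y|^2):\sigma\in I',\ y\in\tau\}$. After a linear change of variables, this is a sector of aperture $O(1/L)$ of the light cone. Multiplication by $\omega_L$ thickens it by $O(L^{-2})$. Fixed smooth multipliers separate the two halves of the cone, and the quoted result applies.
\end{proof}

\subsection*{A.2 Local smoothing}

The next statement follows from decoupling by Wolff's argument \cite{wo}. Let $C_1$ be such that $|w(y)|\leq\frac12C_1|w|$ on $Q$.

\begin{corollaryA}\label{smooth}
If $|f|\leq1$ and the $u$-spectrum of $f$ lies in $I$, then for all $\eta>0$ and $N$,
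\[\int_{|w|\leq\Lambda}|\mathcal Af|^p\ll\Lambda^\eta\int_Q\int_{|u|\leq C_1\Lambda}|f|^p\,du\,dy+\Lambda^{-N}\ .\]
\end{corollaryA}

\begin{proof}
Let $\varphi$ be a Schwartz function on $\R$ whose Fourier transform equals $1$ on $I$ and is supported in $I'$. Put $\mathcal A'g=\omega_L\,\mathcal A(\varphi*_ug)$. For $g$ supported in $\tau\times\R$,
\[\Vert\mathcal A'g\Vert_\infty\ll L^{-m}\Vert g\Vert_\infty,\qquad\Vert\mathcal A'g\Vert_2\ll L\Vert g\Vert_2\ .\]
The second bound is Plancherel's theorem in $(a,b)$ for fixed $c$, followed by integration in $c$. As $m(p-2)=4$, interpolation gives $\Vert\mathcal A'g\Vert_p^p\ll L^{-2}\Vert g\Vert_p^p$. On the other hand, H\"older's inequality gives $(\sum x_\tau^2)^{p/2}\leq L^2\sum x_\tau^p$. So Theorem A\ref{dec} yields $\Vert\mathcal A'g\Vert_p\ll L^\eta\Vert g\Vert_p$, with no condition on the support of $g$.

Apply this with $\Lambda\leq L^2<4\Lambda$ and $g=f\,1_{|u|\leq C_1\Lambda}$. For $|u|\leq\frac12C_1\Lambda$, the function $\varphi*_ug$ differs from $f$ by less than any power of $\Lambda^{-1}$.
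\end{proof}

\begin{thebibliography}{99}

\bibitem{ab} A. Adve, J. Bonifacio, P. Kravchuk, D. Maz\'a\v c, S. Pal, A. Radcliffe and G. Rogelberg, \emph{Weyl bound for trilinear periods via conformal bootstrap}, arXiv:2508.20576.

\bibitem{bfms} U. Bader, D. Fisher, N. Miller and M. Stover, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. 193 (2021), 837--861.

\bibitem{br1} J. Bernstein and A. Reznikov, \emph{Analytic continuation of representations and estimates of automorphic forms}, Ann. of Math. 150 (1999), 329--352.

\bibitem{br2} J. Bernstein and A. Reznikov, \emph{Estimates of automorphic functions}, Moscow Math. J. 4 (2004), 19--37.

\bibitem{br3} J. Bernstein and A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. 172 (2010), 1679--1718.

\bibitem{bjn} V. Blomer, S. Jana and P. Nelson, \emph{The Weyl bound for triple product $L$-functions}, Duke Math. J. 172 (2023), 1173--1234.

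\bibitem{bo} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{bd} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.

\bibitem{ckop} J.-L. Clerc, T. Kobayashi, B. \O rsted and M. Pevzner, \emph{Generalized Bernstein--Reznikov integrals}, Math. Ann. 349 (2011), 395--431.

\bibitem{co} J.-L. Clerc and B. \O rsted, \emph{Conformally invariant trilinear forms on the sphere}, Ann. Inst. Fourier 61 (2011), 1807--1838.

\bibitem{dm} S. G. Dani and G. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. 16 (1993), 91--137.

\bibitem{emv} M. Einsiedler, G. Margulis and A. Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. 177 (2009), 137--212.

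\bibitem{gs} J. Greilhuber and R. Speciel, \emph{Inferring geometric structure from eigenfunction triple products}, arXiv:2611.03619.

\bibitem{hm} R. Howe and C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979), 72--96.

\bibitem{ko} J. Korevaar, \emph{Tauberian theory}, Springer, 2004.

\bibitem{ks} B. Kr\"otz and R. Stanton, \emph{Holomorphic extensions of representations: (I) automorphic functions}, Ann. of Math. 159 (2004), 641--724.

\bibitem{lmw} E. Lindenstrauss, A. Mohammadi and Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, arXiv:2211.11099.

\bibitem{mm} G. Margulis and A. Mohammadi, \emph{Arithmeticity of hyperbolic $3$-manifolds containing infinitely many totally geodesic surfaces}, Ergodic Theory Dynam. Systems 42 (2022), 1188--1219.

\bibitem{rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

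\bibitem{ra} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991), 235--280.

\bibitem{ri} M. Riesz, \emph{L'int\'egrale de Riemann--Liouville et le probl\`eme de Cauchy}, Acta Math. 81 (1949), 1--222.

\bibitem{rs} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994), 195--213.

\bibitem{sa} P. Sarnak, \emph{Integrals of products of eigenfunctions}, Internat. Math. Res. Notices (1994), 251--260.

\bibitem{ss} C. Schildkraut and R. Speciel, \emph{An inverse problem on eigenfunction triple products}, arXiv:2609.16399.

\bibitem{sh} N. Shah, \emph{Closures of totally geodesic immersions in manifolds of constant negative curvature}, in Group theory from a geometrical viewpoint, World Scientific, 1991, 718--732.

\bibitem{wo} T. Wolff, \emph{Local smoothing type estimates on $L^p$ for large $p$}, Geom. Funct. Anal. 10 (2000), 1237--1288.

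\end{thebibliography}

\end{document}
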